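# The square-root law: linear response fails at almost every stochastic unimodal map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the physical measure of a typical chaotic unimodal map responds to a change of parameter. At almost every stochastic parameter, a perturbation of size $s$ changes averages by an amount of order $|s|^{1/2}$, and we give an explicit formula for the leading term. Hence the physical measure is not Whitney differentiable, or even $\frac12$-Hölder, on any set of stochastic parameters of positive measure. The same holds for the Lyapunov exponent. This applies to the quadratic family and to every non-trivial analytic family of symmetric S-unimodal maps.

## 1. Introduction

Let $I=[-1,1]$. A *family* is a real-analytic map $(t,x)\mapsto f_t(x)$ with the following properties. Each $f_t:I\to I$ is even and has negative Schwarzian derivative. Its only critical point is a non-degenerate maximum at $0$, and $f_t(-1)=-1$, $f_t'(-1)>1$. The family is *non-trivial* if some member has a hyperbolic attracting cycle. The quadratic family $t-x^2$, rescaled, is an example.

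A parameter is *stochastic* if $f_t$ has an absolutely continuous invariant probability $\mu_t$. In a non-trivial family, almost every parameter is regular or stochastic [L, ALM]. At almost every stochastic parameter the map is Collet–Eckmann [AM1, AM2] and the critical orbit is typical for $\mu_t$ [AM3]. We study how $\mu_t$ depends on $t$.

### Previous results

For hyperbolic attractors the dependence is differentiable [R1]; this is *linear response*. Ruelle suggested that for unimodal maps it might be differentiable in the sense of Whitney, on a suitable set of parameters. The results of [R2, JR] supported this hope. See [B] for a survey.

The best previous results are due to Baladi, Benedicks and Schnellmann [BBS].

* At almost every stochastic parameter, they proved the upper bound $|s|^{1/2}|\log|s||^{\Gamma}$, $\Gamma>4$, along a set of density one.
* At mixing transversal Misiurewicz–Thurston parameters, a countable set, they proved the lower bound $c|s|^{1/2}$ for one observable along one sequence.

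They conjectured a similar lower bound at more generic parameters. They also asked how large the set of such $s$ is, and whether the logarithmic factor can be suppressed. Baladi and Smania [BS] point out that a bound along a sequence does not rule out Whitney differentiability, and conjecture a threshold at exponent $1/2$ for almost every parameter. For piecewise expanding maps, where differentiability fails only by a logarithmic factor, see [dLS].

### New results

An *observable* is a function
$$\phi_t(x)=\psi(t,x)+\beta\log|f_t'(x)|,\qquad \psi\text{ Lipschitz},\quad \beta\in\mathbb R .$$
Put $R_\phi(t)=\int\phi_t\,d\mu_t$. We call $\phi$ *degenerate at $t$* if its average over every periodic orbit in $\operatorname{supp}\mu_t$ equals $R_\phi(t)$. The *upper logarithmic density* of a set $S$ is
$$\limsup_{r\to0}\frac1{2\log(1/r)}\int_{S\cap\{r<|s|<1\}}\frac{ds}{|s|}.$$

**Theorem A.** *Let $f_t$ be a non-trivial family. For almost every stochastic $t$, and every observable $\phi$ non-degenerate at $t$, the response $\Delta(s)=R_\phi(t+s)-R_\phi(t)$ satisfies the following.*

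**(a)** *There is $C$ such that, for every $\varepsilon>0$,*
$$|s|^{1/2+\varepsilon}\le|\Delta(s)|\le C|s|^{1/2}\big(\log\log(1/|s|)\big)^2$$
*on a set of $s$ of Lebesgue density one at $0$.*

**(b)** *For every $\gamma>0$ there is $C$ such that $C^{-1}|s|^{1/2}\le|\Delta(s)|\le C|s|^{1/2}$ outside a set of upper logarithmic density at most $\gamma$.*

*Moreover:*

**(c)** *For each observable $\phi$, the function $R_\phi$ is not $\frac12$-Hölder on any positive measure set of stochastic parameters at which $\phi$ is non-degenerate. At almost every such parameter, the bound $\Delta(s)=O(|s|^{1/2})$ fails on every set of density one.*

**(d)** *At almost every stochastic parameter, every observable with $\beta\ne0$ is non-degenerate. In particular, (a)–(c) apply to the Lyapunov exponent.*

Thus, at almost every stochastic $t$, the map $t\mapsto\mu_t$ is not weakly differentiable along any set of positive upper density at $t$. Part (b) proves the lower bound conjectured in [BBS] at almost every parameter. Part (c) shows that their logarithmic factor cannot be replaced by a constant.

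Non-degeneracy is the right hypothesis. On the Collet–Eckmann parameters where it fails, $R_\phi$ agrees with one of countably many locally Lipschitz functions, namely averages over continuations of repelling cycles. So $R_\phi$ is approximately differentiable almost everywhere on that set. At a given $t$, the degenerate smooth observables have infinite codimension.

Theorem A rests on a formula that replaces linear response. Write $f=f_t$, $c_j=f^j(0)$, and let $\rho$ be the density of $\mu_t$. Set
$$J=\sum_{j\ge0}\frac{\partial_tf_t(c_j)}{Df^j(c_1)},\qquad \kappa=\rho(0)\sqrt{2/|f''(0)|},$$
$$H(v)=\sum_{j\ge0}\int_{I\cap(-\infty,v)}\frac{\phi_t(f^jy)-R_\phi(t)}{\sqrt{v-y}}\,dy .$$

**Theorem B.** *For almost every non-renormalizable stochastic $t$ in a non-trivial family, $J\neq0$ and $\kappa>0$. There are $\varepsilon>0$ and a set $\Lambda$ of stochastic parameters, of density one at $t$, such that for every observable and $t+s\in\Lambda$,*
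$$R_\phi(t+s)-R_\phi(t)=\kappa\,[H(c_1+Js)-H(c_1)]+O(|s|^{1/2+\varepsilon}).$$

At renormalizable parameters the formula applies to the last renormalization.

We also answer, for these families, the question in [AM3, Remark 6.1]. It asks whether the $L^p$ bound in Theorem C of that paper holds for $p=\infty$.

**Theorem C.** *For almost every stochastic $t$ in a non-trivial family, and every compact forward invariant set $\Sigma\not\ni0$, there is $C$ such that $\mu_t(T)\le C|T|$ for every closed interval $T$ meeting $\Sigma$.*

**Method and credits.** Theorem B comes from transporting one square-root spike of $\rho$ by the perturbed map. The function $H$ is the half-integral of a Birkhoff series. That series has a logarithmic singularity at every preimage of a suitable periodic point, and these singularities make the level sets of $H$ porous. For (c), we use the typicality of the critical orbit to amplify a singularity repeatedly at the critical point.

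The role of spikes goes back to [R3, BBS], and that of half-integrals to [BS]. Birkhoff series are studied as distributions in [GS]. Lemma 1 is a form of the Hofbauer–Keller tower decomposition, and estimates like Lemma 2 go back to [KN].

**Notation.** We identify densities with measures. The total variation norm is $\|\cdot\|$, and $\|u\|_{BV}$ is the variation of $u$ extended by zero to $\mathbb R$. We write $B(x,r)=(x-r,x+r)$ and $S_n\phi=\sum_{j<n}\phi\circ f^j$. A *lap* is a maximal interval of monotonicity. Constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line. We fix $M_0\geq2$ bounding $|f_t'|$ near the parameter considered.

## 2. Quoted results and reduction

For almost every stochastic parameter of a non-trivial family, $f=f_t$ is finitely renormalizable and has the following properties.

* **(H1)** The critical orbit is infinite and recurrent, and $D_n:=|Df^n(c_1)|\ge c\lambda^n$ for some $\lambda>1$.
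* **(H2)** $\eta_n:=\min_{1\le j\le n}|c_j|\ge cn^{-C}$.
* **(H3)** $J\ne0$.
* **(H4)** The orbit of $c_1$ equidistributes to $\mu=\mu_t$, and $\frac1n\log D_n\to\int\log|f'|\,d\mu$.

For (H1)–(H3) see [AM2, Theorem A and §§4–5] and [AM3, §2]. Property (H4) is [AM3, Theorem B and Corollary 1.1].

Let $p$ be the period of the last renormalization. This renormalization persists for nearby parameters. After rescaling, it forms a family, which is non-trivial because regular parameters are dense [ALM]. Replacing $\phi_t$ by $\frac1pS_p\phi_t$ preserves the class of observables, the function $R_\phi$, and degeneracy. Countably many such families suffice. So **we assume that $f$ is non-renormalizable and satisfies (H1)–(H4).**

Put $A=[c_2,c_1]=\operatorname{supp}\mu$. We use the following standard facts about such maps.

* **(F1)** The measure $\mu$ is ergodic and is the only absolutely continuous invariant probability. We have $\rho\ge c$ on $A$, and $\mu(E)\le C|E|^{1/2}$ for Borel sets $E$ [MS, Chapter V, §§3–4].
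* **(F2)** For Lipschitz $u$, $\|f^n_*(u\mu)-(\int u\,d\mu)\mu\|\le C\theta^n\|u\|_{\rm Lip}$ [KN, BLS]; see also [RL].
* **(F3)** Laps of $f^n$ have length at most $C\theta^n$, and all cycles are hyperbolic repelling [NS]. The map $f|A$ is topologically exact [MS], so its periodic measures are weakly dense among its invariant probabilities [Bl].
* **(F4)** If $h$ is an inverse branch of $f^n$, then $|h'|^{-1/2}$ is concave, so $|h'|$ is convex. If $h$ is defined on $B(y,\eta)$ and $a\le\frac12$, then $\log|h'|$ has variation at most $Ca$ on $B(y,a\eta)$. This is the Koebe principle [MS].

We say that a map $h$ has *small distortion* on an interval if $\log|h'|$ has variation at most $1$ there.

## 3. The invariant density

A non-negative convex function $u$ on $B(x,d)$ satisfies
$$u(x)\le\frac1{2d}\int_{B(x,d)}u. \tag{3.1}$$
Let $\nu_0$ be normalized Lebesgue measure on $A$. By (F1), $f^n_*\nu_0\le C\mu$ for all $n$.

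**Lemma 1.** *We have $\rho=\sum_{k\ge1}\rho_k$, where $\rho_k\ge0$, $\|\rho_k\|\le C\theta^k$, and $\rho_k$ is convex on each component of $\mathbb R\setminus\{c_1,\dots,c_k\}$. With $\rho(0):=\sum\rho_k(0)$,*
$$\int_{-u}^u|\rho-\rho(0)|\le Cu^2. \tag{3.2}$$
*In particular $\rho(0)>0$.*

*Proof.* Each lap $P$ of $f^n|A$ has an image with endpoints $c_j,c_k$, where $j<k\le n+2$. Let $h_{n,k}$ be the part of $f^n_*\nu_0$ coming from laps with a given $k$. By (F4), it has the stated convexity.

If $k\le n$, then $f^{n-k}P$ lies in a lap of $f^k$ adjacent to $0$. If $k>n$, then $P$ is one of the two extreme laps. So (F1) and (F3) give $\|h_{n,k}\|\le C\theta^k$.

Since $h_{n,k}\le C\rho$, a subsequence of the Cesàro averages in $n$ converges weakly in $L^1$ for every $k$. The limits $\rho_k$ keep the convexity and the bound. Their sum is an invariant probability density, hence equals $\rho$.

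By (3.1), $\rho_k\le C\theta^k/\eta_k$ on $B(0,3\eta_k/4)$. So $\rho_k$ has Lipschitz constant at most $C\theta^k\eta_k^{-2}$ on $B(0,\eta_k/2)$. Treating $u\le\eta_k/2$ and $u>\eta_k/2$ separately gives
$$\int_{-u}^u|\rho_k-\rho_k(0)|\le C\theta^k\eta_k^{-2}u^2 .$$
Sum over $k$, using (H2). ∎

**Lemma 2.** *For $u$ of bounded variation on $I$, and Borel sets $E$,*
$$\Big\|f^n_*u-\Big(\int u\Big)\mu\Big\|\le C\theta^n\|u\|_{BV},\qquad |f^{-n}E|\le C|E|^{1/2}. \tag{3.3}$$

*Proof.* First let $u$ be supported in $A$, with $\|u\|_{BV}=1$. Put $w=u/\max(c,\sum_{k\le n}\rho_k)$, with $c$ from (F1). Then $w$ is bounded, has variation $O(n)$, and $\|w\rho-u\|\le C\theta^n$.

Average $w$ over windows of length $d$. The result has Lipschitz norm $O(1/d)$. It differs from $w$ by $O(nd)$ in $L^1(dx)$, hence by $O(\sqrt{nd})$ in $L^1(\mu)$, by (F1). Applying (F2) with $d=\theta^{n/2}$ proves the first bound for such $u$.

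The points first entering $A$ at time $j\geq1$ form at most two intervals. Before entering, they stay away from $0$ and spend all but boundedly many steps near the repelling fixed point $-1$. Hence $f^j$ pushes the corresponding part of $u$ to a density on $A$ with $BV$ norm at most $C\theta^j\|u\|_{BV}$. Summing over $j$ gives the first bound in general. It also gives $f^n_*1_I\le C(1+\rho)$, which implies the second. ∎

Let $\Lambda_Q$ be the set of stochastic parameters satisfying (3.3) with $C=Q$ and $\theta=e^{-1/Q}$. It is closed, since both inequalities pass to weak limits. By Lemma 2 and the Lebesgue density theorem, we may assume:

* **(H5)** The parameter $t$ is a density point of some $\Lambda=\Lambda_Q$.

**Proof of Theorem C.** By ergodicity, $\mu(\Sigma)=0$. Suppose $\operatorname{dist}(c_k,\Sigma)\le e^{-ak}$ for some $a>0$ and infinitely many $k$. For large such $k$, the critical orbit stays in any prescribed neighbourhood of $\Sigma$ from time $k$ to time $(1+ca)k$. This contradicts (H4). Therefore
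$$d_k:=\min_{j\le k}\operatorname{dist}(c_j,\Sigma)\ge e^{-o(k)}.$$

If $T$ meets $\Sigma$, then $\int_T\rho_k\le C\theta^k|T|/d_k$. This is trivial when $|T|\ge d_k/2$, and follows from (3.1) otherwise. Sum over $k$.

If the original map has last renormalization period $p$, apply this to the renormalization and to the part of $\bigcup_{j<p}f^{-j}\Sigma$ in its domain. The bound transfers back because $\Sigma$ contains no critical value of $f^j$, $j<p$. ∎

## 4. The Birkhoff series

Translate the parameter so that $t=0$. Since $\|\phi_s-\phi_0\|_\infty=O(s)$, we may work with the fixed function $\phi=\phi_0=\psi+\beta\log|f'|$. Subtract a constant from $\psi$ so that $\int\phi\,d\mu=0$.

By (3.3), $|\{|\phi\circ f^j|>\xi\}|\le Ce^{-c\xi}$. Truncating $\phi$ and using (3.3) again, we get for intervals $T\subset I$
$$\Big|\int_T\phi\circ f^j\Big|\le C\min\big(\theta^j,\ |T|\log(4/|T|)\big). \tag{4.1}$$
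So $G=1_I\sum_{j\ge0}\phi\circ f^j$ is a distribution with a continuous primitive.

The function $\omega(x)=x\log^2(e^2/x)$ is increasing and concave on $[0,1]$. For an interval $B$ and a distribution $F$ with a continuous primitive, define the scale-invariant norm
$$[F]_B=\sup_{T\subset B}\frac{|\int_TF|}{|B|\,\omega(|T|/|B|)},$$
where $T$ runs over intervals. Summing (4.1) gives $[G]_I\le C$, and the same bound for the partial sums.

Let $u\ge0$ be supported in $B$, with superlevel sets consisting of boundedly many intervals. Writing $u=\int_0^\infty1_{\{u>\xi\}}d\xi$ gives
$$\Big|\int uF\Big|\le C[F]_B|B|\int_0^\infty\omega\big(|\{u>\xi\}|/|B|\big)\,d\xi. \tag{4.2}$$
All kernels below have at worst inverse square-root singularities. By (4.1) and the same decomposition, their integrals against $G$ are limits of their integrals against the partial sums. This justifies the integral identities we use. In particular,
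$$H(v)=\int_{-\infty}^vG(y)(v-y)^{-1/2}dy$$
is continuous.

We need five elementary properties.

* **(N1)** $|\int_TuF|\le C\|u\|_{BV}[F]_B|B|\,\omega(|T|/|B|)$ for $T\subset B$.
* **(N2)** $[F]_T\le C\log^2(2|B|/|T|)\,[F]_B$ for $T\subset B$.
* **(N3)** $[F\circ h]_B\le C[F]_{hB}$ if $h$ has small distortion on $B$.
* **(N4)** The function $v\mapsto\int_{-1}^vF(w)(v-w)^{-1/2}dw$ has $C^{1/4}[-1,1]$ norm at most $C[F]_{[-1,1]}$.
* **(N5)** $[F\circ f]_{B(0,d)}\le C[F]_{fB(0,d)}$ for small $d$.

Here (N1) is integration by parts, (N2) follows from the definition, and (N3) follows from (N1).

For (N4), consider the difference of the kernels at $v$ and $v+h$. Its positive and negative parts have superlevel intervals of length at most $C\min(\xi^{-2},(h/\xi)^{2/3})$. Apply (4.2) with $\omega(x)\le Cx^{3/4}$.

For (N5), use (N3) to reduce to $x\mapsto x^2$ on $[0,1]$. The push-forward of $1_T$ is monotone on its support, has integral $|T|$, and is at most $y^{-1/2}$. By concavity, the integral in (4.2) is at most
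$$|T|^{-1}\omega(|T|^2)+\int_{1/|T|}^\infty\omega(\xi^{-2})\,d\xi\le C\omega(|T|).$$

Suppose now that $f^n$ has small distortion on $B$. By (F3), $S_n\phi$ has bounded oscillation on $B$. Since $G=S_n\phi+G\circ f^n$, for $x\in B$, $T\subset B$ and $b\in\mathbb R$ we have
$$[G-S_n\phi(x)-b]_T\le C\big(1+[G-b]_{f^nT}\big). \tag{4.3}$$
In particular, if $B=B(z,d)$, $D=|Df^n(z)|$ and $|f^nz-z'|\le Dd$, then
$$[G-S_n\phi(z)-b]_{B(z,d)}\le C\big(1+[G-b]_{B(z',4Dd)}\big). \tag{4.4}$$

For a point $q\in A$ of period $k$, put
$$a(q)=\frac{S_k\phi(q)}{\log|Df^k(q)|}.$$
Choose a multiple $n$ of $k$ for which $f^n$ maps $B(q,d)$ with small distortion onto an interval of definite length. Then $S_n\phi(q)=-a(q)\log d+O(1)$. So for all small $d$,
$$[G+a(q)\log d]_{B(q,d)}\le C. \tag{4.5}$$
Non-degeneracy means that $a(q)\ne0$ for some $q$.

## 5. Proof of Theorem B

Let $s\in\Lambda$ be small, $g=f_s$, and $L=\log(1/|s|)$. Both $f$ and $g$ are diffeomorphic functions of $x^2$. So $g=\tau\circ f$, where $\tau$ is defined on $[-1,c_1]$ and
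$$\|\tau-\mathrm{id}\|_{C^2}=O(s),\qquad \tau(y)=y+sZ(y)+O(s^2).$$
Thus $J=\sum_{j\geq0} Z(c_{j+1})/Df^j(c_1)$.

Fix $0<\varepsilon<1/4$, to be chosen small. Put $\delta=|s|^{1-\varepsilon}$ and $V=[c_1-\delta,c_1]$. Let $n$ be the first integer with $\delta D_n\ge|s|^\varepsilon$. Then $cL\le n\le CL$, with constants independent of $\varepsilon$. Let $N=\lceil C'L\rceil$, with $C'$ sufficiently large.

### Step 1: shadowing

For $y\in V$ put $w_j=g^j(\tau y)$ and $z_j=f^j(y+Js)$. For $j\le n$, the points $f^jy,w_j,z_j$ lie within $C\delta D_j\le C|s|^\varepsilon$ of $c_{j+1}$. As functions of $y$, they have small distortion and derivative comparable to $D_j$.

This follows by induction. By (H2), each step changes the ratio of the derivative to that along the critical orbit by a factor $1+O(|s|^\varepsilon L^C)$. The perturbations contribute $O(|s|D_j\sum_iD_i^{-1})$ to the distance.

Write $f(w_j)-f(z_j)=a_j(w_j-z_j)$ by the mean value theorem, and put $A_j=a_0\cdots a_{j-1}$. Then $|A_j|\asymp D_j$ and
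$$\frac{w_j-z_j}{A_j}=s\Big[Z(y)+\sum_{i=1}^j\frac{Z(fw_{i-1})}{A_i}-J\Big]+O(s^2).$$
For $i\le i_0:=\lfloor L/(4\log M_0)\rfloor$ we have $\delta D_i\le|s|^{1/2}$. So these terms differ from the corresponding terms of $J$ by $O(|s|^{1/2}L^C)$. Later terms are $O(\lambda^{-i})$. Hence
$$|w_j-z_j|\le C|s|D_j\big(|s|^{1/3}+\lambda^{-\min(j,i_0)}\big)\le C|s|^\alpha\qquad(j\le n),$$
where $\alpha\in(0,1)$ is **independent of $\varepsilon$**.

Put $m=\lfloor\alpha L/(2\log M_0)\rfloor$. Then
$$|w_j-z_j|\le C|s|^{\alpha/2}\quad(j\le n+m),\qquad \|g^k-f^k\|_\infty\le C|s|^{\alpha/2}\quad(k\le m). \tag{5.1}$$

### Step 2: the spike

Let $p(y)=\kappa(c_1-y)^{-1/2}1_V(y)$. Then $\|p\|=2\kappa\sqrt\delta$. Invariance of $\mu$ and (3.2) give $\|\mu|_V-p\|\le C\delta$.

For $j\le n$, let $\nu$ be any of $f^j_*p$, $g^j_*\tau_*p$ and $f^j_*p(\cdot-Js)$. For $h\in\{f,g\}$ and $k\ge0$, we claim that
$$\big\|h^k_*\nu-\|p\|\mu_h\big\|\le CD_j^{-1/2}\theta^k,\qquad h^k_*\nu(E)\le CD_j^{-1/2}|E|^{1/4}. \tag{5.2}$$
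Indeed, $\{p>\xi\}$ is an interval of length at most $C\xi^{-2}$. By Step 1, the push-forward of its indicator has $BV$ norm at most $C/D_j$. Apply (3.3) to it, and use $\int_0^\infty\min(\xi^{-2},x)\,d\xi=2\sqrt x$.

We also have $g^k_*\mu(E)\le C|E|^{1/4}$. So every signed measure $\nu$ against which we integrate $\phi$ in Step 4 satisfies $|\nu|(E)\le CL|E|^{1/4}$. Truncating the logarithm gives, for such measures,
$$\|\nu\|\le x\le\tfrac12\quad\Longrightarrow\quad\int|\phi|\,d|\nu|\le Cx\log(L/x). \tag{5.3}$$

### Step 3: the rest of the measure moves little

Let $\sigma=\mu-\sum_{j=0}^nf^j_*p$. We claim that, for small $\varepsilon$,
$$\|\tau_*\sigma-\sigma\|\le CL|s|^{1/2+\varepsilon/2}. \tag{5.4}$$

Put $U_j=f^{-1}V$ for $1\le j\le n+1$, and $U_j=f^{-1}[c_1-\delta\lambda^{-n},c_1]$ for $n+1<j\le N$. Let $Y$ be the set of $x\in A$, outside the two extreme laps of $f^N|A$, such that $f^{N-j}x\notin U_j$ for $1\le j\le N$. Let $w=f^N_*(\nu_0|_Y)$.

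By Step 1 and (H2), $f^jV\cap V=\emptyset$ for $1\le j\le n$. So the events $f^{N-j}x\in U_j$, $j\le n+1$, are disjoint. Also $\|f_*^k\nu_0-\mu\|\le|s|$ for $k\ge N-n$. Removing these events from $f^N_*\nu_0$ therefore gives $\sigma$, up to an error $O(L\delta)$. By (F1) and (F3), the other exclusions have mass $O(L\sqrt{\delta\lambda^{-n}}+\theta^N)$. Thus
$$\|w-\sigma\|\le CL\big(\delta+\sqrt{\delta\lambda^{-n}}\big). \tag{5.5}$$

Next we bound $w$. The second inequality in (3.3) gives $|f^kT|\ge c|T|^2$ for all intervals $T$. Each side of $c_1$ in its lap of $f^j$ either reaches $\partial I$, or is mapped by some $f^i$, $i<j$, onto the interval between $c_{i+1}$ and $0$. Therefore
$$f^j\text{ maps a neighbourhood of }c_1\text{ diffeomorphically onto }B(c_{j+1},c\eta_j^2). \tag{5.6}$$

Suppose $1\le j\le N$, $f^j$ is monotone between $0$ and $x$, and $|f^jx-c_j|\le c'\delta$. By (5.6) and Koebe, $c_1-f(x)\le Cc'\delta/D_{j-1}$. If $c'$ is small, this forces $x\in U_j$.

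Consequently, a lap contributes to $w(y)$ only if its image contains $B(y,c'\delta)$. By (F4) and (3.1),
$$w(y)\le C\delta^{-1}\mu(B(y,c'\delta))\le C\delta^{-1/2}.$$
Moreover, $w$ is convex between the $O(N)$ points $c_j$ and $f^j(\partial U_j)$. Hence $\|w\|_{BV}\le CL\delta^{-1/2}$, and $\|\tau_*w-w\|\le CL|s|\delta^{-1/2}$. Since $n\ge cL$, this and (5.5) prove (5.4).

### Step 4: an almost invariant measure

Define
$$\tilde\mu=\mu+\sum_{j<n}\big(g^j_*\tau_*p-f^j_*p\big).$$
Using $g_*=\tau_*f_*$ and $f_*\mu=\mu$, we obtain the exact identity
$$g_*\tilde\mu-\tilde\mu=(\tau_*\sigma-\sigma)+\big(g^n_*\tau_*p-f^n_*p\big). \tag{5.7}$$

By Lemma 1 and (F1), $\rho$ is within $O(s^2)$ in $L^1$ of $\min(s^{-2},\sum_{k\le N}\rho_k)$. This function has variation $O(Ns^{-2})$. So (3.3) for $g$, together with (5.2), gives $\|g^N_*\tilde\mu-\mu_g\|\le|s|$.

Apply $g^k_*$ to (5.7), sum over $k<N$, and use (5.3) and (5.4):
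$$\begin{aligned}\int\phi\,d\mu_g={}&\sum_{j<n}\int[\phi(w_j)-\phi(f^jy)]\,p(y)\,dy\\&+\sum_{k<N}\int[\phi(w_{n+k})-\phi(g^kf^ny)]\,p(y)\,dy+O(L^3|s|^{1/2+\varepsilon/2}).\end{aligned}$$
Since $D_n^{-1/2}\le|s|^{1/2-\varepsilon}$, the terms with $k\ge m$ total $O(L^2|s|^{1/2-\varepsilon}\theta^m)$ by (5.2) and (5.3).

In the remaining terms, replace $w_j$ by $z_j$ and $g^kf^n$ by $f^{n+k}$. Where the points are at distance at least $|s|^{\alpha/4}$ from $0$, (5.1) shows that $\phi$ changes by $O(|s|^{\alpha/4})$. The excluded set of $y$ is empty before time $n$. At later times it has $p$-measure $O(|s|^{1/2-\varepsilon+\alpha/16})$ by (5.2), and (5.3) bounds its contribution.

By (5.2) and (5.3) for $f$, extending the resulting sum to infinity costs another $O(L^2|s|^{1/2-\varepsilon}\theta^m)$. Now $\theta^m\le C|s|^{\alpha'}$, with $\alpha'>0$ independent of $\varepsilon$. So for small $\varepsilon$,
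$$\int\phi\,d\mu_g=\int G(y)\,[p(y-Js)-p(y)]\,dy+O(|s|^{1/2+\varepsilon/3}).$$

The integral differs from $\kappa[H(c_1+Js)-H(c_1)]$ by $\int G\,[p_1(\cdot-Js)-p_1]$, where
$$p_1(y)=\kappa(c_1-y)^{-1/2}1_{\{y<c_1-\delta\}}.$$
The kernel $p_1(\cdot-Js)-p_1$ has boundedly many monotone pieces, supremum $O(\delta^{-1/2})$, and $L^1$ norm $O(|s|\delta^{-1/2})$. By (4.2) and concavity, it contributes $O(L^2|s|\delta^{-1/2})$. This proves Theorem B, with $\varepsilon/3$ in place of $\varepsilon$. ∎

## 6. Good times and regular scales

A time $n$ is *$\eta$-good for $x$* if $f^n$ maps an interval about $x$ diffeomorphically onto $B(f^nx,\eta)$.

Suppose $n$ is not $\eta$-good for $x$, and the lap of $f^n$ containing $x$ avoids $\partial I$. Then this lap has an endpoint $e$ with $f^{n-k}e=0$ and $|f^nx-c_k|\le\eta$, for some $1\le k\le n$. By (F3), for any $k_0$,
$$\text{either } k\le k_0\text{ and }|f^nx-c_k|\le\eta,\quad\text{or } k>k_0\text{ and }|f^{n-k}x|\le C\theta^k. \tag{6.1}$$

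**Lemma 3.** *For $x=c_1$, and for $\mu$-almost every $x$, the upper density of times that are not $\eta$-good tends to $0$ with $\eta$.*

*Proof.* Use (H4) for $c_1$, and Birkhoff's theorem otherwise. The first case of (6.1) has upper density at most $Ck_0\sqrt\eta$. In the second case, each time $i=n-k$ accounts for at most $C\log(1/|f^ix|)$ values of $n$. So this case has upper density at most
$$C\int_{|y|\le C\theta^{k_0}}\log(1/|y|)\,d\mu(y).$$
Choose $k_0$ large, and then $\eta$ small. ∎

Fix $r_0$ with $B(c_1,r_0)\subset I$ and $f^2B(c_1,r_0)\subset A$. For $r\le r_0$, let $W(r)$ be the largest length of $f^nB(c_1,r)$, over those $n\geq0$ for which $f^n$ has small distortion on $B(c_1,r)$. For $K\ge2$, call $r$ *$K$-regular* if
$$W(Xr)\ge\frac1{KX}\qquad(1\le X\le r_0/r).$$

**Lemma 4.** *Every small $r$ is $\log^C(1/r)$-regular. The upper logarithmic density of scales that are not $K$-regular tends to $0$ as $K\to\infty$.*

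*Proof.* Given $\eta$ and small $r$, let $j$ be the first time with $rD_j\ge c'\eta$, where $c'$ is a small constant. Then $j\le C\log(1/r)$. If $j$ is $\eta$-good for $c_1$, Koebe gives $W(r)\ge c\eta$. The first assertion now follows from (5.6) and (H2).

Each $j$ arises from a set of $\log r$ of length at most $\log M_0$. So by Lemma 3, the upper logarithmic density of $\{W<a\}$ tends to $0$ with $a$.

For $r'\le r''$ we have $W(r')\ge c(r'/r'')W(r'')$. Suppose $W(Xr)<1/(KX)$. Then $W\le CK^{-1/2}$ on $[Xr,\sqrt KX^2r]$. This interval lies below $r_0$ for large $K$, since $W(Xr)\ge2Xr$. In logarithmic measure, it is at least half of $[r,\sqrt KX^2r]$. The Hardy–Littlewood maximal inequality in the variable $\log r$ gives the second assertion. ∎

If $r$ is $K$-regular, there is $b$ such that
$$[G-b]_T\le C\log^2\big(4KX^2r/|T|\big)\qquad\big(X\ge1,\ T\subset B(c_1,Xr)\big). \tag{6.2}$$
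Indeed, (4.3) and (N2) give this bound with a constant $b_X$ depending on $X$; take $b_X=0$ if $Xr>r_0$. Testing on $T=B(c_1,r)$ gives $|b_X-b_1|\le C\log^2(KX)$.

Put
$$H_r(v)=r^{-1/2}[H(c_1+rv)-H(c_1)].$$
For $K$-regular $r$, $X\geq1$ and $v,v'\in[-X,X]$, we have
$$|H_r(v)-H_r(v')|\le CX^{1/4}\log^2(KX)\,|v-v'|^{1/4}. \tag{6.3}$$
To see this, note that the difference of the two kernels has integral zero, so $G$ may be replaced by $G-b$. After rescaling, apply (N4) on $[-2X,2X]$. On a dyadic shell of size $Y\ge2X$, the kernel has $BV$ norm $O(|v-v'|Y^{-3/2})$. By (N1) and (6.2), that shell contributes $O(|v-v'|Y^{-1/2}\log^2(KY))$. Summing gives (6.3).

## 7. The level sets of $H$

Assume that $\phi$ is non-degenerate, and fix a periodic point $q\in A$ with $a=a(q)\ne0$.

Half-integration is non-local, so distant parts of $G$ might mask the singularity (4.5). The next lemma controls this effect. What matters is that the exponent $9/10$ is less than $1$.

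**Lemma 5.** *Given $C_0$, there is $c>0$ such that the following holds for all large $m$. Suppose that, for some $z,\ell,b$,*

1. *$[G-b+a\log(d/\ell)]_{B(z,d)}\le C_0$ for $0<d\le\ell$;*
2. *$[G-b]_{B(z,d)}\le C_0(m+\log(d/\ell))^2$ for $d\ge\ell$.*

*Then, for every $y\in\mathbb R$, the interval $B(z,\ell)$ contains an interval of length $c\ell m^{-9/10}$ on which $|H-y|>c\sqrt{\ell/m}$.*

*Proof.* For $u\le u_0:=\ell m^{-9/10}$, put $G_u(w)=G(z+uw)-b+a\log(u/\ell)$. Use hypothesis 1 when $Xu\le\ell$. Otherwise use hypothesis 2, noting that then $m\le X^{10/9}$. This gives
$$[G_u]_{[-X,X]}\le CX^{20/9}\qquad(X\ge1). \tag{7.1}$$
By (N1), a kernel with $BV$ norm $O(X^{-7/2})$ on a dyadic shell of size $X$ contributes $O(X^{-5/18})$ there. These contributions are summable.

*A third difference is large.* Put
$$\mathcal D(u)=\sum_{i=0}^3(-1)^i\binom3iH(z-iu),\qquad \chi(w)=\frac2w\sum_{i=0}^3(-1)^i\binom3i(w-i)_+^{1/2},$$
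and $\Phi(u)=\int_0^\infty G(z-uw)\chi(w)\,dw$. Substituting $x=uw$ and differentiating the kernel in $u$ gives
$$\Phi(u_1)-\Phi(u_0)=\int_{u_1}^{u_0}\mathcal D(u)\,u^{-3/2}du. \tag{7.2}$$
Since $\int_0^\infty\big(\sqrt w-(w-i)_+^{1/2}\big)\,dw/w=\pi\sqrt i$, we have
$$\chi_0:=\int_0^\infty\chi=2\pi(3-3\sqrt2+\sqrt3)>0 .$$
The kernel $\chi$ equals $2w^{-1/2}$ on $(0,1)$, and has $BV$ norm $O(X^{-7/2})$ on dyadic shells of size $X\ge1$. Thus (4.2) and (7.1) give
$$\Phi(u)=\chi_0\big(b-a\log(u/\ell)\big)+O(1)\qquad(u\le u_0).$$
Take $u_1=u_0/Y$, with $Y$ a large constant. By (7.2), some $u\in[u_1,u_0]$ satisfies
$$|\mathcal D(u)|\ge\tfrac12\chi_0|a|\sqrt u. \tag{7.3}$$

*Finding the interval.* For this $u$, put $\tilde H(v)=u^{-1/2}(H(z+uv)-y)$. On $[-4,4]$, $\tilde H$ is a quadratic polynomial plus a function of bounded $C^{1/4}$ norm.

Indeed, write $G(z+uw)=G_u(w)+b'$, and start the half-integral at $-X$, to the left of the support. The part of $G_u$ on $[-8,4]$ is controlled by (N4). The part on $[-X,-8]$ gives a function with bounded third derivative, by (7.1). The constant gives $2b'\sqrt{v+X}$, whose third derivative tends to $0$ as $X\to\infty$.

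Suppose that $\{|\tilde H|\le\gamma\}$ meets every subinterval of $[-4,4]$ of length $\gamma$. Then the quadratic polynomial has bounded coefficients. So $\tilde H$ has bounded $C^{1/4}$ norm, and $|\tilde H|\le C\gamma^{1/4}$ on $[-4,4]$. For a small constant $\gamma$, this contradicts (7.3). ∎

**Proposition 6.** *For every $\gamma>0$ there is $C_\gamma$ such that, for every $K\geq2$ and every $K$-regular $r$,*
$$\big|\{v\in[-1,1]:|H_r(v)|\le K^{-C_\gamma}\}\big|\le4\gamma .$$

*Proof.* Let $\mathbb P$ be normalized Lebesgue measure on $B=B(c_1,r)$. Choose $n$ so that $f^n$ has small distortion on $B$ and $|f^nB|\ge1/K$. Then $\|f^n_*\mathbb P\|_{BV}\le CK$. Put $m=\lceil M\log K\rceil$, with $M$ large depending on $\gamma$. Consider the $m$ times $j\in(n+m,n+2m]$.

*Each time is good with high probability.* The at most two laps of $f^j$ that reach an endpoint of $B$ from inside have probability $O(K\theta^m)$. On the other laps, a point for which $j$ is not $\eta$-good satisfies (6.1) at time $j$, with $k\le j-n$.

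For $0\le k\le m/2$, the law of $f^{j-k}x$ is within $CK\theta^{m/2}$ of $\mu$. For $k>m/2$, use the second bound in (3.3). We obtain
$$\mathbb P(j\text{ is not }\eta\text{-good})\le C\big(k_0\sqrt\eta+\theta^{k_0/2}+mK\theta^{m/4}\big)\le\gamma, \tag{7.4}$$
by choosing $k_0$, then $\eta$, then $M$. From now on, constants may depend on $\eta$, but not on $M$ or $K$.

*Each good time gives a hole.* Fix a finite $\eta/4$-dense subset of $A$ consisting of iterated preimages of $q$. Their orbits avoid $0$, by (H1).

Let $j$ be $\eta$-good for $x\in B$, and put $\ell_j(x)=c'/|Df^j(x)|$, with $c'$ small. Koebe and (F3) give
$$|Df^{j-i}(f^ix)|\ge c\,\theta^{-(j-i)}\qquad(i\le j). \tag{7.5}$$
In particular, $cM_0^{-2m}r\le\ell_j(x)\le CK\theta^mr$.

Pull back a point of the finite set along the good branch. We get $z$ with $|z-x|\le C\ell_j(x)$, and an iterate that maps $z$ to $q$ with small distortion on $B(z,\ell_j(x))$. By (4.4) and (4.5), hypothesis 1 of Lemma 5 holds with $\ell=\ell_j(x)$. Hypothesis 2 follows from (6.2); comparison at $d=\ell$ shows that the two constants $b$ differ by $O(m^2)$.

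Let
$$E=\{x\in\bar B:|H(x)-H(c_1)|\le K^{-C_\gamma}\sqrt r\},$$
with $C_\gamma$ large in terms of $M$ and $\eta$. Call the components of $B(c_1,3r)\setminus E$ *gaps*. By Lemma 5, if $x\in E$ and $j$ is good for $x$, then $x$ lies within $C\ell_j(x)$ of an endpoint of a gap $T$ with $|T|\ge cm^{-9/10}\ell_j(x)$.

*Counting.* By (7.5), for a given $x$, only boundedly many good times have $\ell_j(x)$ in a given dyadic range. For a given gap and a dyadic scale $2^{-i}$, the relevant points $x$ have measure $O(2^{-i})$. Together with (7.4), this gives
$$m\big(\mathbb P(E)-\gamma\big)\le\sum_j\mathbb P(x\in E,\ j\text{ good})\le\frac Cr\sum_T\ \sum_{2^{-i}\le Cm^{9/10}|T|}2^{-i}\le Cm^{9/10}.$$
For large $M$, it follows that $\mathbb P(E)\le2\gamma$. ∎

**Proof of Theorem A(a).** By Lemma 4, take $K=\log^C(1/r)$. The upper bound follows from (6.3) and Theorem B. For each fixed $\gamma$ we have $K^{-C_\gamma}=r^{o(1)}$. So Proposition 6 and Theorem B give the lower bound outside a set of upper density $O(\gamma)$. Let $\gamma\to0$. ∎

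**Proof of Theorem A(b).** Fix $K$ so that the scales that are not $K$-regular have upper logarithmic density at most $\gamma$. At a $K$-regular scale $r$, (6.3) and Proposition 6 give
$$|H(c_1+v)-H(c_1)|\asymp|v|^{1/2}\qquad(r/2\le|v|\le r)$$
outside a set of measure $O(\gamma r)$. Average with respect to $dr/r$, and apply Theorem B. The exceptional set has upper logarithmic density $O(\gamma)$. ∎

## 8. The endpoint exponent

We first show that the critical orbit can carry a singularity of $G$ back to $c_1$.

**Lemma 7.** *Let $z$ be $0$ or a periodic point in $A$. There are $\eta_0>0$ and $\eta_0$-good times $j\to\infty$ for $c_1$ such that $f^j(c_1)\to z$.*

*Proof.* By Lemma 3, choose $\eta$ so that the $\eta$-good times for $c_1$ have lower density at least $1/2$. Let $F$ be the set of accumulation points of $f^j(c_1)$ along these times. By (H4), $\mu(F)\ge1/2$.

Choose a Lebesgue density point $x\in F$ that has infinitely many $\eta'$-good times $n_i$, for some $\eta'>0$. We may assume $f^{n_i}x\to x'\in A$. Let $P_i\ni x$ be the corresponding pull-backs of $B(x',\eta'/3)$. They shrink to $x$. By Koebe, the sets $f^{n_i}(F\cap P_i)$ become dense in $B(x',\eta'/3)$.

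Fix $w\in B(x',\eta'/4)$ and $k$ with $f^kw=z$. By (H1), $Df^k(w)\ne0$. For large $i$, we can choose an arbitrarily large $\eta$-good time $j$ with $f^j(c_1)\in P_i$, in such a way that $f^{j+n_i}(c_1)\to w$ as $i\to\infty$. Since $|P_i|<\eta$, the times $j+n_i+k$ are $\eta_0$-good for a fixed $\eta_0$. ∎

Say that $G$ *has slope $a$ at $z$* if there is $C$ with the following property. For every $Y>1$ there are arbitrarily small $\ell$, and constants $b$, such that
$$[G-b+a\log d]_{B(z,d)}\le C\qquad(\ell/Y\le d\le\ell).$$
Several slopes may occur at one point, on different ranges of scales.

**Lemma 8.** *If $\phi$ is non-degenerate, then $G$ has slopes of arbitrarily large absolute value at $0$.*

*Proof.* There is a periodic point $q\in A$ with $a(q)\ne\beta$. If $\beta=0$, this is non-degeneracy. If $\beta\ne0$, then $\int\psi\,d\mu=-\beta\int\log|f'|\,d\mu\ne0$. By (F3), some periodic sum of $\psi$ is non-zero, as required.

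By (4.5), $G$ has slope $a(q)$ at $q$. By Lemma 7 and (4.4), any slope at $q$ or at $0$ is also a slope at $c_1$.

Now use $G=\phi+G\circ f$, (N5), and the bound $[\phi-\beta\log d]_{B(0,d)}\le C$. Since $|fB(0,d)|\asymp d^2$, a slope $a$ at $c_1$ gives a slope $2a-\beta$ at $0$. By induction, $\beta+2^k(a(q)-\beta)$ is a slope at $0$ for every $k\ge1$. ∎

**Proof of Theorem A(c).** Suppose that $R_\phi$ is $\frac12$-Hölder on a positive measure set of non-degenerate parameters. Take our typical parameter to be a density point of this set.

By Lemma 4 and (6.3), there are $K$ and $K$-regular scales $r\to0$ along which $H_r$ converges locally uniformly, with $|H_r(v)|\le C(1+|v|)$. By Theorem B and the density assumption, the limit is $\frac12$-Hölder on $\mathbb R$, with some constant $M$.

For each such $r$, an iterate maps $B(c_1,r)$ with small distortion onto an interval in $A$ of length at least $1/K$. Pull back a point from a fixed, sufficiently dense, finite set of preimages of $0$. We obtain $z_r\in B(c_1,r/2)$ and an iterate mapping $z_r$ to $0$. This iterate has derivative comparable to $1/r$ and small distortion on $B(z_r,cr)$.

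Let $Q_r(u)=u^{-1}\int_{z_r-u}^{z_r}G$. Fix a slope $a$ at $0$, and an integer $i$. By (4.4), there are scales $\ell_r\asymp r$, with implied constants depending on $a$ and $i$, such that
$$|Q_r(2^{-i}\ell_r)-Q_r(\ell_r)|\ge i|a|\log2-C_a. \tag{8.1}$$
Here $C_a$ is independent of $i$ and $r$.

Abel's inversion formula reads $\int_{-\infty}^vG=\pi^{-1}\int_{-\infty}^vH(y)(v-y)^{-1/2}dy$. It gives
$$Q_r(u)-Q_r(2u)=\frac1{2\pi\sqrt u}\int_0^\infty[H(z_r-uw)-H(z_r)]\,k(w)\,dw,$$
where
$$k(w)=w^{-1/2}-2(w-1)_+^{-1/2}+(w-2)_+^{-1/2}$$
has integral zero and is $O(w^{-5/2})$ at infinity. For $u\asymp r$, dominated convergence yields
$$\limsup_{r\to0}|Q_r(u)-Q_r(2u)|\le C_1M,$$
with $C_1$ an absolute constant.

Summing over $i$ dyadic scales in (8.1), and then letting $i\to\infty$, gives $|a|\log2\le C_1M$. This contradicts Lemma 8.

Suppose the last assertion of (c) fails. Then for some $M$, a positive measure set of non-degenerate parameters satisfies
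$$|\{|s|\le r:\ \Delta(s)\text{ is undefined or }|\Delta(s)|>M|s|^{1/2}\}|\le r/4\qquad(r\le1/M).$$
Between two such parameters at distance $r\leq 1/M$, there is a parameter at which the bound holds for both. So their values of $R_\phi$ differ by at most $2M\sqrt r$. This contradicts what we have just proved. ∎

**Proof of Theorem A(d).** Suppose that $\beta\ne0$ and that all periodic sums of $\phi$ in $A$ vanish. Fix a periodic point $q\in\operatorname{int}A$. On the dense set of its iterated preimages in $A$, define $u(z)=S_n\phi(z)$, where $f^nz=q$. This is well defined, and $u=\phi+u\circ f$.

Fix a small $\eta$, and let $z\in B(q,\eta/2)$ be such a preimage. After increasing $n$ by multiples of the period, $f^n$ maps a tiny neighbourhood of $z$ diffeomorphically onto $B(q,2\eta)$. That neighbourhood contains a fixed point $z'\in B(q,\eta)$ of $f^n$. By (F3) and Koebe,
$$|u(z)|=|S_n\phi(z)-S_n\phi(z')|\le C.$$
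Hence $u$ is bounded near every point reached from $B(q,\eta/2)$ by a locally diffeomorphic iterate.

By recurrence, choose $k\geq1$ with $\pm c_k\in\operatorname{int}A$. Neither $0$ nor $-c_k$ is postcritical, because the critical orbit is infinite. By exactness, $u$ is bounded near both points, and hence near $c_{k+1}=f(-c_k)$. But
$$u(z)-u(f^{k+1}z)=S_{k+1}\phi(z)=\beta\log|z|+O(1)$$
is unbounded as $z\to0$. This is a contradiction. ∎
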